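# Locally-iterative $\Delta^{8/5+\varepsilon}$-Coloring in Logarithmic (in $\Delta$) Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linial [FOCS '87] showed that an $n$-vertex network of maximum degree $\Delta$ can be colored with $O(\Delta^2)$ colors in $\log^* n+O(1)$ rounds. All known ways to lower the exponent $2$, while keeping the dependence on $n$ at $O(\log^* n)$, take a number of rounds polynomial in $\Delta$.

We show that logarithmically many rounds suffice. For every constant $\varepsilon>0$, we give a deterministic algorithm that computes a proper $O(\Delta^{8/5+\varepsilon})$-coloring in $O(\log\Delta)+\log^* n$ rounds. The best previous bound for this many colors was polynomial in $\Delta$, even with unbounded messages. Our algorithm is locally-iterative and uses $O(\log n)$-bit messages. Its key component lets different vertices announce their colors bit by bit in different coordinate systems. These systems are chosen so that, on almost every edge, one endpoint can react to the other on more than half of the bits. As applications, we obtain a self-stabilizing algorithm with the same guarantees, and improved algorithms for arbdefective colorings and ruling sets.

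## 1 Introduction

Graph coloring is a basic test of how well a network can break symmetry locally. The network is a graph $G=(V,E)$ with $n$ vertices and maximum degree $\Delta$. Each vertex has a unique identifier in $[n]=\{0,\dots,n-1\}$ and knows $n$ and $\Delta$. In each synchronous round, it exchanges messages with its neighbors $N(v)$. Messages are unbounded in the LOCAL model and have $O(\log n)$ bits in the CONGEST model.

Linial [20] proved that $\Omega(\log^* n)$ rounds are needed to color even a cycle with a constant number of colors. He also showed that $\log^* n+O(1)$ rounds suffice for $O(\Delta^2)$ colors. Much later work asks how many further rounds, as a function of $\Delta$ alone, are needed to shrink this palette. Szegedy and Vishwanathan [24] isolated a particularly simple class of algorithms for this task. We use the formulation of Fu, Yin, and Zheng [11].

**Definition 1.1 (Locally-iterative algorithms).** A coloring algorithm is *locally-iterative* if it maintains proper colorings $\phi_0,\phi_1,\dots$ with two properties:

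- The color $\phi_0(v)$ depends only on the identifier of $v$.
- One fixed rule computes $\phi_t(v)$ from $\phi_{t-1}(v)$ and the multiset $\{\phi_{t-1}(u)\mid u\in N(v)\}$.

Locally-iterative algorithms reach $\Delta+1$ colors in $O(\Delta)$ further rounds [8], and even in $O(\Delta^{3/4}\log\Delta)$ [11]. For unrestricted algorithms, the best bound is $O(\sqrt\Delta+\log^* n)$, due to Fuchs and Kuhn [14]. Allowing more colors has helped only gradually. The best known trade-off, due to Maus [21], gives $O(\Delta^2/T^2)$ colors in $O(T)+\log^* n$ rounds, for $T\le\sqrt\Delta$. Thus $\Delta^{2-\gamma}$ colors cost $\Delta^{\gamma/2}$ rounds, and polylogarithmic time saves only a polylogarithmic factor. In a weakened model, polynomial time is provably necessary for every constant $\gamma>0$ [16].

This leaves a basic question. Can one use $\Delta^{2-\Omega(1)}$ colors with a running time of $\Delta^{o(1)}+O(\log^* n)$, or is Linial's exponent a barrier for all fast algorithms?

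### 1.1 Our results

We show that the exponent $2$ is not a barrier.

**Theorem 1.2 (Locally-iterative coloring).** *For every constant $\varepsilon>0$, there is a deterministic locally-iterative algorithm that produces a proper $O(\Delta^{8/5+\varepsilon})$-coloring within $O(\log\Delta)+\log^* n$ rounds, using messages of $O(\log n)$ bits.*

To our knowledge, this is the first algorithm with $\Delta^{2-\Omega(1)}$ colors and running time $\Delta^{o(1)}+O(\log^* n)$, even in the LOCAL model. The trade-off of [21] needs about $\Delta^{1/5}$ rounds for the same palette, so the dependence on $\Delta$ improves exponentially. Local computation is polynomial in $\Delta$ and $\log n$. The constant in front of $\log\Delta$ is $2^{O(1/\varepsilon)}$. The theorem does not improve the running time for $\Delta+1$ colors.

**An application in self-stabilizing coloring.** A self-stabilizing algorithm [9] must recover from arbitrary corruption of its state. We use the setting of [8, 11]. Identifiers, $n$, $\Delta$, and the program are in read-only memory, and an adversary may overwrite all other memory. The *stabilization time* is the number of rounds after the last corruption until the output is correct and stays correct.

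**Theorem 1.3 (Self-stabilizing coloring).** *For every constant $\varepsilon>0$, there is a self-stabilizing algorithm for proper $O(\Delta^{8/5+\varepsilon})$-coloring with stabilization time $O(\log\Delta)+\log^* n$. In each round, a vertex sends the same $O(\log n)$-bit message to all its neighbors.*

**Further applications.** Arbdefective colorings, defined in Section 2, underlie the sublinear-time algorithms for $(\Delta+1)$-coloring. With $c$ colors, arbdefect $O(\Delta/\sqrt c)$ is achievable in $O(\log^* n)$ rounds [17]. Known algorithms for polynomially smaller arbdefect take time polynomial in $c$ [8, 12].

**Corollary 1.4.** *For every constant $\varepsilon>0$ and every $c\ge2$, an $O(\Delta/c^{5/8-\varepsilon})$-arbdefective $c$-coloring can be computed deterministically in $O(\log c+\log^* n)$ CONGEST rounds.*

A *$(2,r)$-ruling set* is an independent set that is within distance $r$ of every vertex.

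**Corollary 1.5.** *For all constants $\varepsilon>0$ and $r\ge1$, a $(2,r)$-ruling set can be computed deterministically in $O(\Delta^{(8/5+\varepsilon)/r})+\log^* n$ CONGEST rounds.*

For every $r\ge9$, this improves the bound $O(\Delta^{2/(r+2)})+\log^* n$ of [21]. The known lower bound in this regime is $\Omega(\Delta^{1/r})$ [2].

### 1.2 Related work

The time for reducing Linial's palette to $\Delta+1$ colors fell from $O(\Delta\log\Delta)$ [18, 24] to $O(\Delta)$ [5, 17], and then to sublinear bounds [4, 10, 12, 14, 22]. Linial also asked whether far fewer than $\Delta^2$ colors are possible in time polylogarithmic in $n$. Barenboim and Elkin [6] answered this with $O(\Delta^{1+\eta})$ colors in $O(\log\Delta\log n)$ rounds. Ghaffari and Kuhn [15] obtained $\Delta+1$ colors in $O(\log^2\Delta\log n)$ rounds. Both bounds contain a factor $\log n$, which ours avoids. The monograph [7] covers the earlier history.

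Hefetz, Kuhn, Maus, and Steger [16] study a model in which a vertex receives only the *set* of its neighbors' messages. There, $O(\Delta^{1+\eta})$ colors require $\Omega(\Delta^{(1-\eta)/3})$ rounds. Our algorithm uses only the *multiset* of messages. Hence, for $\eta>3/5$, their bound fails as soon as vertices can count repeated messages.

We use several known ideas:

- Sweeping through the vertices once forwards and once backwards is due to Barenboim and Elkin [5]. Fuchs and Kuhn [13] generalize this method and show that a broad class of two-sweep algorithms cannot beat defect $\Delta/\sqrt c$ with $c$ colors.
- Orienting each edge and making only one endpoint responsible for it is the idea behind arbdefective coloring [6].
- Fixing colors bit by bit with conditional expectations appears in [3, 15]. Those algorithms control a global sum of conflicts, whereas we need a guarantee at every vertex.
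- Section 4 uses the standard method of storing and rechecking an entire execution [1, 19].

The new ingredient is the family of coordinate systems in Section 3.4.

## 2 Preliminaries

Logarithms are binary. We use $\Delta$ only as an upper bound on degrees, so we may assume that it exceeds a large absolute constant.

**Graph coloring.** A coloring is *proper* if adjacent vertices have different colors. It is *$d$-defective* if each vertex has at most $d$ neighbors of its own color. It is *$d$-arbdefective* if it comes with an orientation of the edges in which each vertex has at most $d$ out-neighbors of its own color. A coloring with arbdefect less than $1$ is proper.

**Theorem 2.1 (Linial [20]).** *A proper $m$-coloring can be turned in one round into a proper coloring with at most $4\Delta^2\lceil\log m\rceil^2$ colors. Each vertex needs only its own color and the colors of its neighbors.*

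To recall the construction, let $k=\lceil\log m\rceil$ and take a prime $q\in(\Delta k,2\Delta k]$. Read each color as a polynomial of degree less than $k$ over $\mathbb F_q$. A vertex picks a point of $\mathbb F_q^2$ that lies on the graph of its own polynomial and on no neighbor's graph.

**Polynomials.** For $p\in\mathbb F_2[z]$ or $p\in\mathbb F_2[z]^2$, let $[p]_j$ be the coefficient of $z^j$. Let $\operatorname{ord}p$ be the least $j$ with $[p]_j\ne0$, where $\operatorname{ord}0=\infty$. On $\mathbb F_2[z]^2$ we use the bilinear form
$$B(p,q)=p_1q_1+p_1q_2+p_2q_2 .$$
Checking the three cases shows that
$$B(d,d)=1\qquad\text{for every nonzero }d\in\mathbb F_2^2. \tag{1}$$

## 3 The Locally-iterative Coloring Algorithm

**A natural but insufficient attempt.** Let the vertices choose $N$-bit colors one bit at a time. Suppose that $v$ chooses a bit after its neighbor $u$ has announced the same bit. Then one of the two choices of $v$ rules out a collision with $u$. By choosing greedily, $v$ can halve its potential number of collisions with such neighbors. If $v$ is the later vertex on $\lambda$ bits against every neighbor it is responsible for, then at most $\Delta2^{-\lambda}$ of these neighbors end up with its color.

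Alternating forward and backward sweeps gives each endpoint of an edge $\lambda\approx N/2$, and thus about $\Delta^2$ colors. A single sweep gives the later endpoint $\lambda=N$. However, a sweep of $T$ rounds can only order $T$ classes of vertices, and it does nothing for edges inside a class. To lower the exponent, we need an unequal split of the bits on all but a polynomially small fraction of the edges at each vertex. We therefore need to order polynomially many classes in very few rounds.

**Our approach.** We obtain this order from algebra. Each vertex gets a *type*, and each type has its own linear coordinate system on the palette. A vertex announces the coordinates of its color in its own system. When two types differ, a coordinate of one vertex can be forced by earlier coordinates of both, under the hypothesis that their colors collide. A forced coordinate is as useful as one that the neighbor has already announced. For any two types that differ early, one of them will have about $5/8$ of its coordinates forced.

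The algorithm has three phases. The *Linial phase* computes a proper coloring, whose colors we call *labels*. The *typing phase* assigns types so that few neighbors have types with a long common prefix. The *coloring phase* chooses the final colors.

The last two phases have two parameters, a real $\delta\in(0,1/10]$ and an even integer $\Lambda\ge2$. Put
$$R=2^{\lceil 21/\delta\rceil},\qquad s=\delta\Lambda+1 .$$
A type is a string $a=(a_0,\dots,a_{\Lambda-1})$ with $a_i\in\mathbb F_2^2$. For vertices $v$ and $u$, let $\ell(v,u)\in\{0,\dots,\Lambda\}$ be the length of the longest common prefix of their types. We first state the guarantee of each phase.

**Lemma 3.1 (Linial phase).** *In $r^*\le\log^* n+O(1)$ rounds, the vertices obtain labels that form a proper coloring with at most $\Delta^8$ colors. All intermediate colorings are proper. All the colors held by one vertex during this phase can be stored together in $O(\log n)$ bits.*

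**Lemma 3.2 (Typing phase).** *Suppose the labels form a proper coloring with at most $2^{20\Lambda}$ colors. In $R\Lambda$ rounds, the vertices obtain types such that every vertex $v$ satisfies*
$$\sum_{u\in N(v)}2^{\ell(v,u)}\le(\Lambda+1)\,2^{2s}\,\Delta .$$

**Lemma 3.3 (Coloring phase).** *Given such labels and any types, the vertices obtain in $3R\Lambda$ rounds an orientation of the edges and colors from a palette of size $2^{4\Lambda}$. For every vertex $v$, the number of out-neighbors with the color of $v$ is at most*
$$2^{3s-5\Lambda/2}\sum_{u\in N(v)}2^{\ell(v,u)} .$$

Together, the last two lemmas give a $2^{4\Lambda}$-coloring with arbdefect at most
$$32(\Lambda+1)\,2^{-(5/2-5\delta)\Lambda}\,\Delta. \tag{2}$$

### 3.1 The Linial phase

*Proof of Lemma 3.1.* Let $n_0=n$ and $n_{i+1}=4\Delta^2\lceil\log n_i\rceil^2$. Let $r^*$ be the first index with $n_{r^*}\le\Delta^8$. Starting from the identifiers, apply Theorem 2.1 for $r^*$ rounds.

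We have $n_{i+1}\le\max\{\Delta^4,16\lceil\log n_i\rceil^4\}$, which gives the usual bound $r^*\le\log^* n+O(1)$ (see [7]). For $i<r^*$ we have $n_i>\Delta^8$. Since $\Delta$ is large, it follows that
$$n_{i+1}\le4n_i^{1/4}\lceil\log n_i\rceil^2\le\sqrt{n_i}.$$
Hence $\sum_{i\le r^*}\lceil\log n_i\rceil=O(\log n)$. ∎

### 3.2 Passes and the greedy rule

The other two phases share a schedule and a rule for making choices.

**The schedule.** Assign to each label a word in $[R]^{\Lambda/2}$, so that words of different labels agree in at most $\delta\Lambda$ positions. The greedy Gilbert–Varshamov construction does this. Indeed, a given word agrees in more than $\delta\Lambda$ positions with at most $2^{\Lambda/2}R^{\Lambda/2-\delta\Lambda}$ words. So the construction finds at least $R^{\delta\Lambda}2^{-\Lambda/2}\ge2^{20\Lambda}$ words. All vertices compute the same assignment locally. Let $w(v)$ be the word of $v$.

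A *pass* consists of steps $j=0,\dots,\Lambda-1$, each lasting $R$ rounds numbered $0,\dots,R-1$. In each step, every vertex chooses and announces one symbol. Vertex $v$ acts in round $w_i(v)$ of step $2i$, and in round $R-1-w_i(v)$ of step $2i+1$. We say that $v$ *trails* $u$ in a step if $v$ acts in a strictly later round of that step.

**Lemma 3.4.** *Let $u$ and $v$ be adjacent, and let $I$ be an interval of steps of a pass. Then $v$ trails $u$ in at least $|I|/2-s$ steps of $I$.*

*Proof.* The interval contains at least $|I|/2-1$ pairs $\{2i,2i+1\}$. All but at most $\delta\Lambda$ of them have $w_i(v)\ne w_i(u)$. In each such pair, $v$ trails $u$ exactly once. ∎

**The greedy rule.** Consider a phase made of one or more passes, and number its steps consecutively. When $v$ acts in step $k$, it knows its own symbols and those of a neighbor $u$ from all earlier steps. It also knows the symbol of $u$ in step $k$ if it trails $u$ there. We call these symbols *visible*.

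A *test* of $v$ consists of a neighbor $u$, a weight $\omega\ge0$, and a set of *bad* pairs of symbol strings, one string for $v$ and one for $u$. The test *fails* if the strings actually chosen form a bad pair.

The test has *lead* $\lambda_k\ge0$ in step $k$ if the following holds. For any values of the visible symbols, at most a $2^{-\lambda_k}$ fraction of the choices of $v$ in step $k$ can be completed, together with those values, to a bad pair. The *total lead* of the test is $\lambda=\sum_k\lambda_k$.

**Lemma 3.5.** *Suppose that $v$ knows its tests and their leads at the start of the phase. Then $v$ can choose its symbols so that, whatever its neighbors do, the total weight of its failing tests is at most $\sum_{\text{tests}}\omega\,2^{-\lambda}$.*

*Proof.* Call a test *alive* if the symbols that $v$ has chosen or received so far can be completed to a bad pair. Let $K$ be the set of steps in which $v$ has yet to act, and define
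$$\Phi=\sum_{\text{alive tests}}\omega\,2^{-\sum_{k\in K}\lambda_k}.$$
Receiving a symbol can only remove tests from the sum, so it cannot increase $\Phi$.

Suppose that $v$ acts in step $k$ with a uniformly random symbol. An alive test stays alive with probability at most $2^{-\lambda_k}$. If it does, its contribution is multiplied by $2^{\lambda_k}$. So the expected new value of $\Phi$ is at most the old value. Vertex $v$ chooses the first symbol that minimizes the new value, and therefore $\Phi$ never increases.

Initially, $\Phi\le\sum\omega\,2^{-\lambda}$. Once all symbols are known, $\Phi$ is the total weight of the failing tests. ∎

### 3.3 The typing phase

This phase is a single pass with symbols in $\mathbb F_2^2$. The string chosen by a vertex is its type.

*Proof of Lemma 3.2.* Vertex $v$ has one test for each neighbor $u$ and each $h\in\{0,\dots,\Lambda\}$. The test has weight $2^h$, and a pair of strings is bad if they agree in their first $h$ symbols.

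If $v$ trails $u$ in a step $j<h$, then only one of its four choices can lead to a bad pair. So the test has lead $2$ in that step. By Lemma 3.4, its total lead is at least $h-2s$.

By Lemma 3.5, the failing tests have total weight at most $(\Lambda+1)\,\Delta\,2^{2s}$. For every neighbor $u$, the test with $h=\ell(v,u)$ fails, which proves the bound. ∎

### 3.4 The coloring phase

**Coordinates.** A color is a triple
$$X=(U,Y,W)\in\mathbb F_2[z]\times\mathbb F_2[z]^2\times\mathbb F_2[z]$$
in which all entries have degree less than $\Lambda$. There are $2^{4\Lambda}$ colors. For a type $a$, define
$$x_a=\sum_{0\le i<\Lambda}a_iz^i,\qquad y_a=\sum_{0\le i<j<\Lambda}B(a_i,a_j)\,z^{i+j}.$$
The pair $(x_a,y_a)$ is the ordered product of the elements $(a_iz^i,0)$ in the Heisenberg group defined by $B$, though we will not need this fact. For a color $X$, put
$$g_a(X)=Y+x_aU,\qquad f_a(X)=W+y_aU+B\bigl(x_a,g_a(X)\bigr).$$

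The *$a$-coordinates* of $X$ are the first $\Lambda$ coefficients of each of $f_a(X)$, $g_a(X)$, and $U$. They are $\mathbb F_2$-linear in $X$. From them one recovers $U$, then $Y$, and then $W$. Since they consist of $4\Lambda$ bits, every string of coordinates describes exactly one color.

**Algorithm description.** The phase has three passes. In step $j$, a vertex of type $a$ chooses

- the bit $[f_a]_j$ in the first pass,
- the pair of bits $[g_a]_j$ in the second pass,
- the bit $[U]_j$ in the third pass.

Its output is the color with these $a$-coordinates.

The orientation is determined by the types. Let $a\ne b$ be two types, let $\ell$ be the first index at which they differ, and let $d=a_\ell+b_\ell$. Write
$$a\to b\quad\text{if}\quad B(b_\ell,d)=0 .$$
By (1), we have $B(a_\ell,d)+B(b_\ell,d)=B(d,d)=1$. So exactly one of $a\to b$ and $b\to a$ holds. An edge whose endpoints have types $a\to b$ is oriented towards the endpoint of type $b$. An edge whose endpoints have equal types is oriented towards the smaller label.

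Vertex $v$ has one test of weight $1$ for each out-neighbor $u$. A pair of strings is bad if they describe the same color, each read in the coordinates of its owner. Vertex $v$ applies the greedy rule to these tests, with the leads given in Lemma 3.7 below.

**Analysis.** We first compare two coordinate systems.

**Lemma 3.6.** *Let $a$ and $b$ be types. Put $\xi=x_a+x_b$ and $Q=y_a+y_b+B(x_b,\xi)$. Then for every color $X=(U,Y,W)$,*
$$g_a(X)+g_b(X)=\xi U, \tag{3}$$
$$f_a(X)+f_b(X)=QU+B\bigl(\xi,g_a(X)\bigr). \tag{4}$$
*If $a\to b$ and $\ell$ is the first index at which they differ, then $\operatorname{ord}\xi=\ell$ and $\operatorname{ord}Q\ge2\ell+1$.*

*Proof.* Equation (3) is immediate, since the characteristic is $2$. It gives $B(x_b,g_b)=B(x_b,g_a)+B(x_b,\xi)U$. Substituting this into the definition of $f_b$ and adding $f_a$ gives (4).

Now let $a\to b$ and $d=a_\ell+b_\ell$. The lowest term of $\xi$ is $dz^\ell$. Write $x_a=p+x'_a$ and $x_b=p+x'_b$, where $p=\sum_{i<\ell}a_iz^i$ is the common part. Split the sum defining $y_a$ into three ranges: $i<j<\ell$, then $i<\ell\le j$, and then $\ell\le i<j$. This gives
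$$y_a=y_0+B(p,x'_a)+y'_a ,$$
where $y_0$ depends only on the common prefix and $\operatorname{ord}y'_a\ge2\ell+1$. The same holds for $b$. Since $\xi=x'_a+x'_b$, we get
$$Q=B(p,\xi)+y'_a+y'_b+B(p+x'_b,\xi)=y'_a+y'_b+B(x'_b,\xi).$$
Hence $Q\equiv B(b_\ell,d)\,z^{2\ell}\pmod{z^{2\ell+1}}$. This coefficient is zero because $a\to b$. ∎

For the reverse direction of the edge, the corresponding polynomial has order exactly $2\ell$. The asymmetry is only one power of $z$. The next lemma shows that it forces one bit in each of the first $\Lambda-\ell$ steps of the second pass.

**Lemma 3.7.** *Let $u$ be an out-neighbor of $v$, and let $\ell=\ell(v,u)$. The test of $v$ for $u$ has the following leads in step $j$.*

| Pass | Lead in step $j$ |
|---|---|
| first | $1$ if $j<\ell$ and $v$ trails $u$; otherwise $0$ |
| second | $\mathbf 1[\,j<\Lambda-\ell\,]+\mathbf 1[\,v\text{ trails }u\,]$ |
| third | $1$ if $j<\Lambda-\ell$ or $v$ trails $u$; otherwise $0$ |

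*Its total lead is at least $5\Lambda/2-\ell-3s$.*

*Proof.* Let $a$ be the type of $v$ and $b$ the type of $u$. Either $a\to b$, or $a=b$ and $\ell=\Lambda$. In the latter case $\xi=0$ and $Q=0$. In both cases, $\operatorname{ord}\xi\ge\ell$ and $\operatorname{ord}Q\ge2\ell+1$.

Fix a step and the values of the visible symbols. Bad pairs correspond to colors $X$, through the $a$-coordinates and the $b$-coordinates of $X$. All coordinates are linear. So the colors consistent with the visible values form either the empty set or a coset of the space
$$Z=\{X\mid\text{all visible }a\text{- and }b\text{-coordinates of }X\text{ are zero}\}.$$
The number of choices of $v$ that can be completed to a bad pair is therefore at most the number of values that its current coordinate takes on $Z$. We bound this number. Below, $X=(U,Y,W)\in Z$, and we omit the argument $X$.

*First pass.* Suppose that $j<\ell$ and $v$ trails $u$. By (4), $\operatorname{ord}(f_a+f_b)\ge\ell$. Hence $[f_a]_j=[f_b]_j=0$, and the lead is $1$.

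*Second pass.* If $a=b$, then $j<\Lambda-\ell$ is impossible. If moreover $v$ trails $u$, then $[g_a]_j=[g_b]_j=0$, which is more than we claim.

So let $a\to b$ and $d=a_\ell+b_\ell$. The earlier symbols give
$$\operatorname{ord}f_a,\ \operatorname{ord}f_b\ge\Lambda,\qquad \operatorname{ord}g_a,\ \operatorname{ord}g_b\ge j .$$
By (3), $\operatorname{ord}(\xi U)\ge j$, and so $\operatorname{ord}U\ge j-\ell$. We derive two restrictions on $[g_a]_j$.

1. Suppose that $j<\Lambda-\ell$. We have $\operatorname{ord}(QU)\ge(2\ell+1)+(j-\ell)=j+\ell+1$. Compare the coefficients of $z^{j+\ell}$ in (4). The left side contributes $0$ because $j+\ell<\Lambda$, and $QU$ contributes $0$ as well. Since $\operatorname{ord}\xi=\ell$ and $\operatorname{ord}g_a\ge j$, what remains is
$$B\bigl(d,[g_a]_j\bigr)=0 .$$
By (1), the linear form $B(d,\cdot)$ is nonzero. So this allows two of the four values.

2. Suppose that $v$ trails $u$. Then $[g_b]_j=0$, and (3) gives $[g_a]_j=[\xi U]_j$. The lowest term of $\xi$ is $dz^\ell$, and $\operatorname{ord}U\ge j-\ell$. Therefore
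$$[g_a]_j\in\{0,d\},$$
which again allows two values.

If both restrictions apply, then $[g_a]_j=0$, because $B(d,d)=1$. This proves the second row.

*Third pass.* Now $\operatorname{ord}g_a,\operatorname{ord}g_b\ge\Lambda$, so (3) gives $\operatorname{ord}(\xi U)\ge\Lambda$. If $j<\Lambda-\ell$, then $a\ne b$ and $\operatorname{ord}\xi=\ell$, and hence $[U]_j=0$. If $v$ trails $u$, then $[U]_j=0$ because $u$ has just announced this same coordinate.

*The total.* Apply Lemma 3.4 to the intervals $[0,\ell)$, $[0,\Lambda)$, and $[\Lambda-\ell,\Lambda)$ in the three passes, respectively. The total lead is at least
$$\Bigl(\frac\ell2-s\Bigr)+\Bigl(\Lambda-\ell+\frac\Lambda2-s\Bigr)+\Bigl(\Lambda-\ell+\frac\ell2-s\Bigr)=\frac{5\Lambda}2-\ell-3s .\qquad∎$$

*Proof of Lemma 3.3.* Vertex $v$ can compute its tests and their leads from its own label and type and those of its neighbors. The test for an out-neighbor $u$ fails exactly when $u$ and $v$ output the same color. By Lemmas 3.5 and 3.7, the number of failing tests is at most $\sum_{u\in N(v)}2^{-5\Lambda/2+\ell(v,u)+3s}$. ∎

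### 3.5 Proof of the main theorem

Assume $\varepsilon\le1$ and set $\delta=\varepsilon/10$. Let $\Lambda\ge2$ be the smallest even integer for which (2) is less than $1$.

**Correctness.** The choice of $\Lambda$ gives $\Delta<2^{5\Lambda/2}$. So the Linial phase uses at most $\Delta^8\le2^{20\Lambda}$ labels, as Lemma 3.2 requires. By (2), no vertex has an out-neighbor of its own color. Every edge is oriented, so the coloring is proper.

**Palette and running time.** By minimality, $\Lambda=O(\log\Delta)$ and $2^{(5/2-5\delta)\Lambda}=O(\Delta\log\Delta)$. The number of colors is therefore
$$2^{4\Lambda}=O\bigl((\Delta\log\Delta)^{8/(5-\varepsilon)}\bigr)=O(\Delta^{8/5+\varepsilon}).$$
The number of rounds is $r^*+4R\Lambda=O(\log\Delta)+\log^* n$.

**Locally-iterative form.** We encode the state of a vertex as its current color.

- During the Linial phase, the color consists of the round number and the current Linial color.
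- During the other two phases, it consists of the round number, the label, and the symbols chosen so far.
- In the last round, the vertex switches to its output, encoded in $[2^{4\Lambda}]$, and keeps it forever. All earlier colors are encoded by integers outside this range.

Every intermediate coloring is proper, since adjacent vertices have different Linial colors or different labels. Each color has $O(\log n+\Lambda)=O(\log n)$ bits. The potential $\Phi$ is a sum over neighbors, and each term is determined by the current colors of the two endpoints. So the update depends only on the vertex's own color and the multiset of neighboring colors.

Finally, the words of the schedule can be constructed in time polynomial in $\Delta$. Deciding whether a test is alive amounts to solving a linear system over $\mathbb F_2$. This completes the proof of Theorem 1.2. ∎

## 4 The Self-stabilizing Coloring Algorithm

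The general transformation of [1, 19] stores and rechecks an entire execution, which usually leads to long messages. Here it is cheap, because all the choices made by one vertex fit in $O(\log n)$ bits.

Each vertex keeps a *record* with one fixed-width entry for each of its $r^*$ Linial colors and each of its $4\Lambda$ symbols. By Lemma 3.1, the record has $O(\log n)$ bits.

In the fault-free execution of Section 3, each entry is computed in a definite round, which we call its *due round*. The rule for an entry reads only identifiers and entries with earlier due rounds, at the vertex and its neighbors. In particular, the rule for a symbol first reads the labels. From the labels it determines which other symbols are due earlier, and it ignores the rest.

In every round, each vertex broadcasts its identifier and its record. It then recomputes every entry by that entry's rule, using the records from the start of the round. If a rule is undefined on corrupted data, it returns $0$. The output of the vertex is the color described by the type and coordinates in its record.

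**Lemma 4.1.** *Let $T_0$ be the last round in which the adversary acts, and let $\tau\ge0$. At the end of every round $t\ge T_0+\tau$, all entries with due round at most $\tau$ have their fault-free values.*

*Proof.* We use induction on $\tau$. There is nothing to prove for $\tau=0$. Let $t\ge T_0+\tau+1$, and consider an entry with due round at most $\tau+1$. In round $t$, its rule reads identifiers and entries with due round at most $\tau$. Identifiers are in read-only memory. The entries read are correct at the end of round $t-1$, by the induction hypothesis. So the rule returns the fault-free value. ∎

*Proof of Theorem 1.3.* Apply Lemma 4.1 with $\tau=r^*+4R\Lambda$. From round $T_0+\tau$ on, every vertex outputs the color that it has in the fault-free execution. By Theorem 1.2, these colors form a proper $O(\Delta^{8/5+\varepsilon})$-coloring. ∎

## 5 Conclusion

We have shown that $O(\log\Delta)$ rounds after Linial's algorithm suffice to lower the exponent of the palette from $2$ to $8/5+\varepsilon$, with a locally-iterative algorithm that can also be made self-stabilizing. The gain comes from letting neighbors describe the same palette in different coordinates.

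We do not know whether $8/5$ is the best exponent achievable in polylogarithmic time. Any family of coordinate systems with larger leads, or with more types for the same leads, is a candidate for improving it. Our construction also uses its $\Theta(\log\Delta)$ sequential steps in an essential way, and it remains open whether $\Delta^{2-\Omega(1)}$ colors are possible in $O(\log^* n)$ rounds. A third question is whether these coordinate systems can speed up $(\Delta+1)$-coloring.

## Appendix A: Proofs of the Corollaries

*Proof of Corollary 1.4.* We use the following theorem of Kuhn [17]: for every integer $p\ge1$, a $\lfloor\Delta/p\rfloor$-defective coloring with $O(p^2)$ colors can be computed deterministically in $O(\log^* n)$ CONGEST rounds.

We may assume that $\varepsilon\le1$. We may also assume that $c$ exceeds a large constant, since otherwise one color suffices. Let $\delta=\varepsilon/10$, and let $\Lambda$ be the largest even integer with $2^{4\Lambda}\le c$.

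Apply Kuhn's theorem with $p=2^{3\Lambda}$, and use the resulting $O(2^{6\Lambda})\le2^{20\Lambda}$ colors as labels. Set aside the edges whose endpoints have equal labels, and orient them by identifiers. Each vertex has at most $\Delta2^{-3\Lambda}$ such edges.

On the remaining graph the labels form a proper coloring. Run the typing and coloring phases there, which takes $4R\Lambda=O(\log c)$ rounds. By (2), the total arbdefect is at most
$$\Delta2^{-3\Lambda}+32(\Lambda+1)\,2^{-(5/2-\varepsilon/2)\Lambda}\,\Delta=O(\Delta/c^{5/8-\varepsilon}).\qquad∎$$

*Proof of Corollary 1.5.* Compute a proper coloring with $c=O(\Delta^{8/5+\varepsilon})$ colors by Theorem 1.2. Then use the digit-by-digit procedure of [23], which we recall.

Write each color with $r$ digits in base $b=\lceil c^{1/r}\rceil$, and let $S_0=V$. In stage $i=1,\dots,r$, go through the $b$ values of the $i$-th digit in increasing order, one value per round. A vertex of $S_{i-1}$ joins $S_i$ in its round unless a neighbor has joined $S_i$ in an earlier round.

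Every vertex of $S_{i-1}$ is within distance $1$ of $S_i$. Hence every vertex is within distance $r$ of $S_r$. Adjacent vertices of $S_i$ have the same $i$-th digit. So adjacent vertices of $S_r$ would have the same color, and $S_r$ is independent.

The procedure takes $rb=O(\Delta^{(8/5+\varepsilon)/r})$ rounds. For constant $r$, this dominates the $O(\log\Delta)$ term of Theorem 1.2. ∎
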